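\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title{A family of projective Calabi--Yau 3--folds without unipotent monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non rigid, simply connected, smooth projective Calabi--Yau 3-fold all of whose degenerations have finite monodromy. Its Hodge numbers are $h^{1,1}=13$ and $h^{2,1}=1$, and its periods are parametrized by a compact Shimura curve of discriminant 6. The 3-fold is fibred in K3 surfaces, whose periods are those of a family of isotrivial elliptic K3 surfaces with an automorphism of order 3.
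\end{abstract}

\maketitle

\section{Introduction}

By a Calabi--Yau 3-fold we mean a smooth projective 3-fold with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$. Mirror symmetry studies a family of such 3-folds near a boundary point with maximal unipotent monodromy. Rohde \cite{R}, Garbagnati and van Geemen \cite{GvG} and Garbagnati \cite{G} found families with no such point, and showed that they are parametrized by ball quotients. Cynk and van Straten \cite{CvS} found further families among double octics, and one of these has no boundary point at infinite distance (cf.\ \cite[Section 2.4.1]{Mo}).

To our knowledge, each of the known non rigid projective families still has a boundary point with monodromy of infinite order, such as a cusp or a conifold point. This leaves a more basic question: does every non rigid Calabi--Yau 3-fold admit a degeneration of its Hodge structure? The question is related to the conjecture of Ooguri and Vafa \cite{OV} that the moduli spaces of string theory are not compact. We show that the answer is negative. Let $\omega=e^{2\pi i/3}$ and $K=\Q(\omega)$.

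\begin{theorem}\label{main}
There is a simply connected, smooth projective Calabi--Yau 3-fold $Y$ with $h^{1,1}=13$ and $h^{2,1}=1$ which has the following properties.
\begin{enumerate}
\item $H^3(Y,\Q)$ is a 2-dimensional $K$-vector space. The intersection form comes from a Hermitian form $h$ of signature $(1,1)$ which does not represent zero.
\item The monodromy group of any family of Calabi--Yau 3-folds deformation equivalent to $Y$ lies in $U(h)$, and contains no unipotent element except the identity. In particular, over a punctured disc the monodromy on $H^3$ has finite order.
\item The period map of such a family takes values in a compact Shimura curve, attached to the quaternion algebra over $\Q$ of discriminant 6.
\end{enumerate}
\end{theorem}

The method of \cite{R} and \cite{G} cannot give such an example. There an automorphism of order 3 or 4 makes $H^3$ a unimodular Hermitian lattice of signature $(1,h^{2,1})$ over $\Z[\omega]$ or $\Z[i]$, and such a lattice represents zero as soon as $h^{2,1}>0$. In our example $\omega$ acts only on rational cohomology.

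In Section \ref{sec:K3} we consider a family of isotrivial elliptic K3 surfaces similar to those of \cite{G}, and we restrict it to a conic depending on a parameter $k$. This gives a variation of Hodge structures on a lattice $T$ of rank 6. In Section \ref{sec:lattices} we replace $T$ by a neighbour $M$ in the sense of Kneser, and we glue $M(2)$ to a lattice $N$ with finite monodromy. This change is designed so that the singular fibres contribute nothing to $H^3$, and so that no flopping curve is orthogonal to all the divisors. In Section \ref{sec:CY} the Torelli theorem produces a new K3 fibration $Y_k\to\PP^1$, and we prove that it has a smooth projective Calabi--Yau model. (For Calabi--Yau 3-folds built from period maps of K3 surfaces of Picard number 19, see \cite{DHNT}.) In Section \ref{sec:VHS} we prove Theorem \ref{main}.

The table describes the seven singular fibres. The second and third columns give the index of the local monodromy, which is a transvection.
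\[
\begin{array}{|c|c|c|c|c|c|}\hline
\text{Point}&T&M&N&\text{Fibre of }Y_k&\chi\\ \hline
p_1,p_2&1&2&\text{identity}&\text{two rational surfaces}&24\\
p_3&4&2&\text{identity}&\text{two rational surfaces}&24\\
q_0,q_1,q_2&2&1&\text{4 sign changes}&\text{one rational surface}&18\\ \hline
\infty&\multicolumn{2}{c|}{\text{order }2}&\text{6 sign changes}&\text{three rational surfaces}&18\\ \hline
\end{array}
\]

\section{The K3 surfaces $S_{x,y}$}\label{sec:K3}

Root lattices are negative definite, a root is a vector of square $-2$, and $L(2)$ is the lattice $L$ with its form doubled. Let $J=\Z a\oplus\Z b$ be a primitive isotropic sublattice of $L$. A {\it transvection of index $n$ along $J$} is an isometry of the form
\[ m\longmapsto m\pm n\big((m,a)b-(m,b)a\big). \]

We will use the following facts on Kulikov models $\cK$ over a disc (cf.\ \cite{F}, \cite[Section 3]{AE}). Suppose that $\cK_0$ is a union of two rational surfaces $V_1,V_2$ meeting along an anticanonical elliptic curve $E$. Then $\chi(V_1)+\chi(V_2)=24$, the monodromy on $H^2$ is a transvection of index 1 along a lattice $J\simeq H^1(E,\Z)$, and
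\begin{equation}\label{eq:gr}
J^\perp/J\simeq\{(D_1,D_2)\in H^2(V_1,\Z)\oplus H^2(V_2,\Z): D_1\cdot E=D_2\cdot E\}/\Z(E,-E).
\end{equation}
A generator of the relative canonical bundle has a period with nonzero limit on each nonzero vector of $J$.

\subsection{The lattice $T$}
Let $0,1,x^3,y^3$ be distinct, and consider the elliptic K3 surface
\[ S_{x,y}:\quad w^2=v^3+u f(u)^3,\qquad f(u)=(u-x^3)(u-y^3)(u-1), \]
with the 2-form $\eta=du\wedge dv/w$. It has a fibre of type $II$ over $u=0$, three fibres of type $I_0^*$ over the zeroes of $f$, and a fibre of type $IV$ over $\infty$. The fibre of type $II$ excludes torsion sections, so the trivial lattice $U\oplus D_4^3\oplus A_2$ is primitive.

Its orthogonal complement has rank 6 and discriminant group $(\Z/2)^6\times\Z/3$, and the discriminant form is integral on the 2-part. Hence this complement is $T(2)$, where $T$ is an even lattice of signature $(2,4)$ and determinant 3.

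The automorphism $v\mapsto\omega v$ makes $T$ a free $\Z[\omega]$-module of rank 3. Up to a constant, the periods of $\eta$ are the hypergeometric integrals
\begin{equation}\label{eq:hyp}
\int u^{-1/6}f(u)^{-1/2}\,du ,
\end{equation}
whose monodromy is described in \cite{DM}.

The group $T/2T$ is the discriminant group of $D_4^3$. The three simple components over $u=x^3$ which do not meet the zero section correspond to the values $v/f=-\omega^jx$, and we label them by $\omega^j\in\F_4^*$. We do the same with $y$ and with $1$ in place of $x$. This gives
\begin{equation}\label{eq:F4}
T/2T=\F_4^3,\qquad (m,m')\equiv\sum_{i=1}^3\mathrm{Tr}(m_i\overline{m_i'})\pmod 2 .
\end{equation}

\subsection{The restriction to a conic}
For $k\in\C^*$ we consider the conic
\[ xy+2k(x+y)+k^2=0 . \]
On this conic $S_{x,y}$ depends only on $t=x+y$, and
\[ (x-y)^2=t^2+8kt+4k^2,\qquad x^2+xy+y^2=(t+k)^2 . \]
The numbers $0,1,x^3,y^3$ fail to be distinct at $t=-k/2$, where $xy=0$, and at the six points
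\[ p_{1},p_2=(-4\pm2\sqrt3)k,\qquad p_3=-k,\qquad q_j=\frac{\omega^{2j}-k^2}{2k+\omega^j}\quad(j=0,1,2). \]
We have $x=y$ at $p_1$ and $p_2$. At $p_3$ the conic is tangent to the lines $x=\omega^{\pm1}y$. At $q_j$ one of $x,y$ equals $\omega^j$. We exclude finitely many $k$, so that these seven values of $t$ are finite and distinct.

Let $B=\C\setminus\{p_1,p_2,p_3,q_0,q_1,q_2\}$. We fix standard free generators of $\pi_1(B)$, one around each of the six points, whose product is a loop around $\infty$.

\begin{prop}\label{prop:T}
The lattices $T$ form a variation of Hodge structures on $B$, and $\eta$ generates its Hodge bundle. The monodromy acts on $T/2T$ through the exchange of the first two coordinates. Up to this exchange the following statements hold.
\begin{enumerate}
\item At each of the six points the monodromy is a transvection along a $\Z[\omega]$-submodule $J$, as follows:
\[
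\begin{array}{c|c|c|c}
&p_1,p_2&p_3&q_j\\ \hline
\text{index}&1&4&2\\
J/2J&\F_4(1,1,0)&\F_4(1,\omega,0)&\F_4(1,0,\omega^j)
\end{array}
\]
The period of $\eta$ on a nonzero vector of $J$ has a nonzero limit.
\item At $\infty$ the monodromy is $-1$ on a unimodular sublattice $P$ of rank 4 and $+1$ on $P^\perp$, and $P/2P=\{(0,*,*)\}$. After the base change $t=s^{-2}$ the variation extends over $s=0$, and $s^{-3}\eta$ generates its Hodge bundle there.
\item The monodromy fixes no nonzero vector of $T$.
\end{enumerate}
\end{prop}

\begin{proof}
The action on $T/2T$ is clear from the labelling. At $x=0$ the surface acquires a fibre of type $IV^*$ and remains a K3 surface. A turn of $x^3$ around $0$ acts on \eqref{eq:hyp} as a complex reflection of order 3, since $1-\frac16-\frac12=\frac13$. So a turn of $x$ acts trivially, and the variation and its generator $\eta$ extend over $t=-k/2$.

(1) Suppose that $\varepsilon=x^3-y^3$ has a simple zero, at a point where $x=\omega^jy$. We blow up $u-y^3=\varepsilon=0$ in the base of the elliptic fibration, and put $u-y^3=\varepsilon u'$, $v=\varepsilon^2v'$, $w=\varepsilon^3w'$. Resolving the rational double points gives a Kulikov model with two components, on which $\eta$ is a generator. So the monodromy has index 1 in $T(2)$, that is, index 2 in $T$.

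The new component is the rational elliptic surface with two fibres of type $I_0^*$. Its 2-torsion sections meet these fibres in the components with equal values of $v/f$. By \eqref{eq:gr}, such a section minus the zero section lifts to an integral class in $(J\oplus U\oplus D_4^2)\otimes\Q$. Its image in \eqref{eq:F4} is a nonzero multiple of $(1,\omega^j,0)$, so this vector spans $J/2J$. The collision of $x^3$ with $1$ is treated in the same way.

This settles $q_j$. It also settles $p_3$, where $\varepsilon$ has a double zero. At $p_1$ and $p_2$ the monodromy is the half twist of $x^3$ and $y^3$. This is a pseudo-reflection of \eqref{eq:hyp} whose square is the transvection just found, so it is a transvection of index 1.

(2) We may assume that $x\sim t$ and $y\to-2k$. Putting $v=x^3v'$ and $w=x^{9/2}w'$ we obtain
\[ w'^2=v'^3+u(u-y^3)^3(u-1)^3(x^{-3}u-1)^3,\qquad \eta=x^{-3/2}\,du\wedge dv'/w'. \]
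At $x^{-1}=0$ this is a K3 surface with trivial lattice $U\oplus D_4^2\oplus E_8$. The orthogonal complement is $P(2)$, with $P$ unimodular and $P/2P=\{(0,*,*)\}$. The monodromy of the new family is trivial on $P$. The original family is its quadratic twist by $x$, so it has monodromy $-1$ on $P$. This monodromy is a product of transvections, so its determinant over $K$ is 1. Hence it is trivial on $P^\perp$, which has rank 1 over $\Z[\omega]$.

(3) An invariant vector is orthogonal to the six lattices $J$, and these span $T/2T$.
\end{proof}

\section{The lattices $M$ and $\Lambda_0$}\label{sec:lattices}

\subsection{The neighbour $M$}
Let $e$ be a generator of the module $J$ at $p_1$ with $e\equiv(1,1,0)$ modulo 2. We set
\[ L=\{m\in T:(m,e)\text{ is even}\},\qquad M=L+\Z\,\tfrac{e}{2}. \]
Then $M$ is an even lattice of determinant 3, and $M\cap T=L$.

At $q_j$ we choose a generator $a_j$ of $J$ which is congruent to $(1,0,\omega^j)$ or $(0,1,\omega^j)$. We put $b_j=2\omega a_j$ and $b=b_0$.

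\begin{prop}\label{prop:M}
The lattice $M$ is preserved by the monodromy. On $M$ the transvections at $p_1,p_2,p_3$ have index 2. The transvection at $q_j$ has index 1, along $\Z a_j\oplus\Z b_j$. Moreover:
\begin{enumerate}
\item $b_j\equiv b$ modulo $2M$;
\item $b,a_0,a_1,a_2$ are linearly independent in $M/2M$;
\item $(b,a_j)$ is even, and $(a_i,a_j)$ is odd for $i\neq j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e'=e+2z$ be isotropic, with $z\in T$. Then $(e,z)=-(z,z)$ is even, so $z\in L$ and $e'/2\in M$. The monodromy fixes $e$ modulo $2T$, so it preserves $L$ and $M$.

At $p_1$ and $p_2$ we have $J=\Z[\omega]e'$ for such a vector $e'$, and $J\subset L$. So $M\cap J_\Q=\Z\frac{e'}2\oplus\Z\omega e'$, and the index is doubled. At $p_3$ and $q_j$ the line $J/2J$ does not contain $e$ and is not orthogonal to $e$. So $M\cap J_\Q=J\cap L$ has index 2 in $J$, and the index is halved.

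By \eqref{eq:F4} we have $a_j\in L$ and $\omega a_j\notin L$. This gives the basis $a_j,b_j$ and proves (1). The vectors $e,a_0,a_1,a_2$ are independent in $T/2T$, and $b\notin 2M$, which proves (2). Finally $b\in 2T$, and $(a_i,a_j)\equiv\mathrm{Tr}(\omega^{i-j})=1$ for $i\ne j$.
\end{proof}

\subsection{The lattice $\Lambda_0$}
Let $\epsilon_1,\dots,\epsilon_9$ be orthogonal vectors of square $-2$, and let
\[ N=\Big\{\sum n_i\epsilon_i: n_i\in\Z,\ \sum n_i\text{ even}\Big\}\simeq D_9(2). \]
We write $\langle\ ,\ \rangle$ for the form on $M(2)\oplus N$, and we keep $(\ ,\ )$ for the form on $M$. The sets
\[ \Sigma_0=\{2,3,4,5\},\qquad \Sigma_1=\{1,3,6,7\},\qquad \Sigma_2=\{1,2,8,9\} \]
meet pairwise in one element. The symmetric difference of all three is $\{4,\dots,9\}$.

\begin{defi}
Let $\Lambda_0$ be the lattice generated by $M(2)\oplus N$ and the vectors
\[ g=\frac b2+\epsilon_1,\qquad g_j=\frac{a_j}2+\frac12\sum_{i\in\Sigma_j}\epsilon_i\quad(j=0,1,2). \]
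\end{defi}

These four vectors have square $-2$, and all the products are integral by Proposition \ref{prop:M}(3). So $\Lambda_0$ is an even lattice of signature $(2,13)$. The glue group $\Lambda_0/(M(2)\oplus N)\simeq(\Z/2)^4$ injects into both $\frac12M/M$ and $N_\Q/N$. In particular $M(2)$ and $N$ are primitive in $\Lambda_0$.

\begin{prop}
The lattice $\Lambda_0$ embeds primitively in the K3 lattice $\Lambda$.
\end{prop}

\begin{proof}
Since $\det M$ is odd, we can choose four vectors of $M$ which are dual to $b,a_0,a_1,a_2$ modulo 2. Together with $g,g_0,g_1,g_2$ they span an even unimodular $\Z_2$-lattice of rank 8. The four chosen vectors span a totally singular subspace of it modulo 2, so this lattice is $U^4$. Its complement in $\Lambda_0\otimes\Z_2$ is even of rank 7, so it embeds primitively in $U^7$. Hence $\Lambda_0\otimes\Z_2$ embeds primitively in $U^{11}\otimes\Z_2\simeq\Lambda\otimes\Z_2$.

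For odd $p$ the discriminant group of $\Lambda_0\otimes\Z_p$ is cyclic, so there is a primitive embedding over $\Z_p$ too. The signatures are compatible, so $\Lambda_0$ embeds in $\Lambda_\Q$ by the Hasse--Minkowski theorem. By Witt's theorem we can modify $\Lambda$ at finitely many primes to get an even unimodular lattice containing $\Lambda_0$ primitively. This lattice is isometric to $\Lambda$.
\end{proof}

We fix such an embedding and put $I=\Lambda_0^\perp$. It has signature $(1,6)$.

We let the free group $\pi_1(B)$ act on $\Lambda_\Q=M_\Q\oplus N_\Q\oplus I_\Q$ as follows. On $M$ it acts by the monodromy, and on $I$ it acts trivially. On $N$ the loops around the $p_i$ act trivially, and the loop around $q_j$ changes the signs of the $\epsilon_i$ with $i\in\Sigma_j$. We call $\gamma_j$ the action of the loop around $q_j$, and $\gamma_\infty$ the action of the loop around $\infty$.

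\begin{prop}\label{prop:Lambda}
This action preserves $\Lambda$, and its invariant lattice is $I$. The loops around the $p_i$, and the squares $\gamma_j^2$, act on $\Lambda$ as transvections of index 1. The isometry $\gamma_\infty$ is an involution, whose anti-invariant lattice has rank 10 and discriminant group $(\Z/2)^{10}$.
\end{prop}

\begin{proof}
A transvection of index 2 of $M$ has index 1 for $M(2)$, hence for $\Lambda$. To see that $\gamma_j$ preserves $\Lambda$, it suffices to prove that $(\gamma_j-1)\lambda\in\Lambda_0$ for $\lambda\in\Lambda_0^*$. Put $\alpha=\langle\lambda,a_j\rangle$, $\beta=\langle\lambda,b_j\rangle$ and $n_i=\langle\lambda,\epsilon_i\rangle$. Then $\alpha$ and $\beta$ are integers, and
\[ (\gamma_j-1)\lambda=\pm\tfrac12(\alpha b_j-\beta a_j)+\sum_{i\in\Sigma_j}n_i\epsilon_i . \]
Since $b_j/2+\epsilon_i$ and $g_j$ lie in $\Lambda_0$, the numbers $n_i-\beta/2$ are integers, and their sum over $\Sigma_j$ is congruent to $\alpha$ modulo 2. So $(\gamma_j-1)\lambda\equiv\alpha g+\beta g_j$ modulo $M(2)\oplus N$, as required. The invariant lattice is $I$ by Proposition \ref{prop:T}(3), since the $\Sigma_j$ cover $\{1,\dots,9\}$.

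The anti-invariant lattice $\Lambda^-$ of $\gamma_\infty$ is spanned over $\Q$ by $P$ and $\epsilon_4,\dots,\epsilon_9$. The space $P/2P$ does not contain $e$ and is not orthogonal to $e$. So $M\cap P_\Q=P\cap L$ has determinant 4, and $\Lambda^-$ meets $M(2)\oplus N$ in the lattice $(P\cap L)(2)\oplus D_6(2)$, of determinant $2^{14}$.

The glue class of a vector of $\Lambda^-$ lies in the group of order 4 generated by $g$ and $g_0+g_1+g_2$. Hence $|\det\Lambda^-|\geq2^{10}$. On the other hand $\Lambda^-$ is 2-elementary of rank 10, so equality holds.
\end{proof}

The next statement is the reason why our 3-folds are projective.

\begin{prop}\label{prop:roots}
Let $\delta=m/2+n$ be a root of $\Lambda_0$, with $m\in M$ and $n\in N_\Q$.
\begin{enumerate}
\item $\delta$ is not orthogonal to any positive definite plane of $M_{\mathbb R}$.
\item If $\delta$ is orthogonal to an isotropic plane $J\subset M$, then $m$ is a nonzero vector of $J_\Q$.
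\item For $J=\Z a_j\oplus\Z b_j$, the lattice $(\Lambda_0\cap J^\perp)/J$ contains no irreducible root system of rank greater than 4.
\end{enumerate}
\end{prop}

\begin{proof}
All the squares in $M(2)\oplus N$ are divisible by 4. So the glue class of $\delta$ is not zero, and $m\neq0$. The vector $n$ either has integral coordinates with odd sum, or has at least four coordinates in $\frac12+\Z$. In both cases $\langle n,n\rangle\leq-2$, so $(m,m)\geq0$. Since $M$ has signature $(2,4)$, this proves (1) and (2).

In (3), the class of $\delta$ modulo $J$ is determined by $n$, and its glue class lies in the span of $g$ and $g_j$. So $n$ is one of the vectors $\pm\epsilon_i$ or $\frac12\sum_{i\in\Sigma_j}\pm\epsilon_i$. These form a root system of type $D_4+5A_1$.
\end{proof}

\section{The Calabi--Yau 3-folds $Y_k$}\label{sec:CY}

\subsection{The K3 fibration}
We extend the Hodge structures on $M_\Q=T_\Q$ to $\Lambda$ by declaring $N$ and $I$ to be of type $(1,1)$. This gives a variation of Hodge structures of K3 type on $B$.

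Fix $t_0\in B$. By Proposition \ref{prop:roots}(1), no root of type $(1,1)$ at $t_0$ is orthogonal to $I$. So there is a primitive class in $I$ of positive square which is orthogonal to none of these roots. We use it as a polarization. By the Torelli theorem, the surjectivity of the period map and Borel's algebraicity theorem, our variation is the second cohomology of an algebraic family of polarized K3 surfaces over a Zariski open subset of $B$. The Picard group of its generic fibre, over $\C(t)$, spans $I_\Q$.

\begin{defi}
Let $Y_k\to\PP^1$ be a relative minimal model of this family. It is a projective $\Q$-factorial 3-fold with terminal singularities. Let $\Omega=dt\wedge\eta$, where $\eta$ is now regarded as a 2-form on the fibres of $Y_k$.
\end{defi}

We need the following form of the theory of Kulikov models.

\begin{prop}[cf.\ \cite{F}, \cite{SB}, \cite{AE}]\label{prop:Kul}
Let $\cX\to\Delta$ be a projective degeneration of K3 surfaces over a disc, with terminal singularities and relatively nef canonical class. Assume that the monodromy is trivial or a transvection of index 1. Then, after shrinking $\Delta$, there are a Kulikov model $\cK\to\Delta$ and a bimeromorphic morphism $\pi:\cK\to\cX$ which contracts only finitely many smooth rational curves. The fibre $\cK_0$ is a K3 surface in the first case, and a union of two rational surfaces in the second.
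\end{prop}

\begin{proof}
We recall why no base change is needed. In the first case the period map extends over $0$, and we pull back the Kuranishi family of a K3 surface with the limit period.

In the second case the period map extends to the partial compactification of the period domain defined by $J$. It is transversal to the boundary divisor because the index is 1. Near each boundary point this space carries a family of quasi-polarized surfaces, with smooth total space and tautological period map, whose fibres over the boundary are Kulikov surfaces with two components (\cite{F}, \cite[Section 7]{AE}). We pull back this family.

In both cases we get a Kulikov model over $\Delta$, which is bimeromorphic to $\cX$ by the Torelli theorem. The two models are minimal, so they are isomorphic in codimension 1. By \cite[Theorems 1 and 2]{SB}, after elementary modifications of the Kulikov model, the strict transform of a general very ample divisor of $\cX$ is nef and semiample. It defines $\pi$.
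\end{proof}

\subsection{The smoothness and the Hodge numbers of $Y_k$}

\begin{prop}\label{prop:CY}
The 3-fold $Y_k$ is a smooth, simply connected Calabi--Yau 3-fold with $h^{1,1}=13$ and $h^{2,1}=1$.
\end{prop}

\begin{proof}
Let $c\in\PP^1$. In Steps 1--3 we construct a smooth model, projective over a Zariski neighbourhood of $c$, on which $\Omega$ has no zeroes or poles.

If $c$ is $q_j$ or $\infty$, we pass to a double cover of such a neighbourhood, ramified at $c$. We write $s$ for its local coordinate and $G=\{1,\sigma\}$ for its group. Otherwise we make no base change and put $G=1$. Let $\cX$ be any $G$-equivariant relative minimal model of the resulting family (cf.\ \cite[Example 2.21]{KM}). It is projective over the base and terminal, and its $G$-invariant divisors are $\Q$-Cartier. In particular every class of $I$ has a multiple which comes from an invariant Cartier divisor on $\cX$. By Proposition \ref{prop:Lambda} we can apply Proposition \ref{prop:Kul} near the point over $c$.

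\smallskip
{\it Step 1: $\pi:\cK\to\cX$ is an isomorphism, and $G$ preserves each component of $\cX_0$.}
Let $C$ be a contracted curve. The divisors coming from $I$ have degree zero on $C$. If $\cK_0$ is a K3 surface, then $C$ is a root of $\Lambda_0$ orthogonal to the period, which contradicts Proposition \ref{prop:roots}(1).

Now let $\cK_0=V_1\cup_EV_2$. If $C$ does not meet $E$, then it is a $(-2)$-curve, and it moves to a sphere in the nearby fibres. The class of this sphere is a root of $\Lambda_0$. It is invariant under the local monodromy, hence orthogonal to $J$, and its period tends to zero. This contradicts Proposition \ref{prop:roots}(2). So $C$ is a $(-1)$-curve on $V_1$ or $V_2$, and $C\cdot V_1=\pm1$. If $G$ preserves the components of $\cX_0$, then they are $\Q$-Cartier, and no such curve exists.

It remains to exclude the case in which $c=q_j$ and $\sigma$ exchanges the components. Let $n$ be the number of contracted curves, and let $\overline V_i$ be the blow down of $V_i$ along them. Then $\sigma$ identifies $\overline V_1$ with $\overline V_2$, so $2b_2(\overline V_1)+n=20$. Each $D\in H^2(\overline V_1,\Q)$ of degree zero on $E$ gives a class $(D,-\sigma D)$ in \eqref{eq:gr}, on which $\gamma_j$ acts as $-1$. These classes span a space of dimension at least $b_2(\overline V_1)-2$. The $(-1)$-eigenspace of $\gamma_j$ on $J^\perp/J$ has dimension 4, so $n\geq8$.

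Attach to each contracted curve the pair $(C,0)$ or $(0,-C)$, according to the component which contains it. The differences of these pairs form a root system $A_{n-1}$ in $J^\perp/J$, orthogonal to $I$. This contradicts Proposition \ref{prop:roots}(3).

If $G=1$, then $\cX$ is the required model, because $\eta$ generates its relative canonical bundle by Proposition \ref{prop:T}. The fibre is smooth for $c\in B$. For $c=p_i$ it has two components and Euler characteristic 24.

\smallskip
{\it Step 2: the fibre over $\infty$.}
Here $\cX$ is a smooth family, and $\sigma$ acts on the K3 surface $\cX_0$ as a non symplectic involution inducing $\gamma_\infty$. By Proposition \ref{prop:Lambda} its invariants are $(r,a)=(12,10)$. By Nikulin's formula \cite[Theorem 4.2.2]{N}, it fixes a curve of genus $(22-r-a)/2=0$ and $(r-a)/2=1$ further rational curve.

The form $\Omega=-2\,ds\wedge s^{-3}\eta$ is invariant and nowhere zero on $\cX$. Along the two fixed curves $\sigma$ acts as $\mathrm{diag}(1,-1,-1)$. We blow up these curves and take the quotient, which gives the required model. Its fibre consists of $\cX_0/\sigma$, with multiplicity 2, and of two rational ruled surfaces, with multiplicity 1. Its Euler characteristic is $14+2+2=18$.

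\smallskip
{\it Step 3: the fibres over $q_j$.}
The involution $\sigma$ preserves $V_1$, $V_2$ and $\eta$. So it preserves the residue of $\eta$ on $E$, and acts on $E$ as a translation.

Suppose that this translation is not trivial. Since $\sigma$ preserves a nowhere vanishing 2-form on $V_i\setminus E$, its fixed points on $V_i$ are isolated. There are four of them by the holomorphic Lefschetz formula. So $\sigma$ has trace 2 on each $H^2(V_i)$, and trace $2+2-2=2$ on \eqref{eq:gr}. But $\gamma_j$ has trace $18-8=10$ on $J^\perp/J$, a contradiction.

Hence $\sigma$ fixes $E$ pointwise. As $\sigma^*s=-s$, it is the identity on exactly one component, say $V_1$. On $V_2$ it fixes $E$ and $\nu$ isolated points, and the holomorphic Lefschetz formula gives
\begin{equation}\label{eq:Lef}
K_{V_2}^2+\nu=4 .
\end{equation}

We run the equivariant relative minimal model program for $K_\cX+\varepsilon V_2$, with $\varepsilon>0$ small. After finitely many flops it contracts $V_2$. Everything proved so far applies to the flopped models. So we may assume that there is a $G$-extremal contraction $\varphi:\cX\to\cX'$ with exceptional locus $V_2$. Then $-K_{V_2}=E$ is $\varphi$-ample. On the contracted curves every invariant divisor is proportional to $V_2$. So any combination of contracted curves which has degree zero on $E$ gives a class of $J^\perp/J$ orthogonal to $I$.

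If $\varphi(V_2)$ is a point, then $V_2$ is a del Pezzo surface, of degree at most 4 by \eqref{eq:Lef}. Its root system is irreducible of rank at least 5, against Proposition \ref{prop:roots}(3). So $\varphi$ makes $V_2$ a conic bundle with $d=8-K_{V_2}^2=4+\nu$ singular fibres. Their components give a root system $D_d$. By Proposition \ref{prop:roots}(3) again, $d=4$ and $\nu=0$.

The fixed locus of $\sigma$ on $\cX$ is therefore $V_1$, and $\cX/\sigma$ is smooth. Since $E$ is a bisection of the conic bundle, $\sigma$ preserves each conic. The node of a singular conic is fixed, so it lies on $E$. The two branches are transversal to $E$, so $\sigma$ exchanges them. Thus $D=V_2/\sigma$ is a $\PP^1$-bundle over $\PP^1$.

The divisor $V_2$ has degree $-2$ on a conic, so $D$ has degree $-1$ on its own rulings. By the criterion of Fujiki and Nakano \cite{FN}, $\cX'/\sigma$ is smooth and $\cX/\sigma$ is its blow up along a smooth rational curve. The form $\Omega=2s\,ds\wedge\eta$ has divisor $V_1+V_2$ on $\cX$, hence divisor $D$ on $\cX/\sigma$, hence divisor zero on $\cX'/\sigma$.

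So $\cX'/\sigma$ is the required model. Its fibre is irreducible, and is the disjoint union of $V_1\setminus E$ and a copy of $\PP^1$. Since $\chi(V_2)=8$, its Euler characteristic is $16+2=18$.

\smallskip
{\it Step 4: the Hodge numbers.}
Over a neighbourhood of $c$, the model just constructed and $Y_k$ are two projective $\Q$-factorial terminal minimal models. By \cite[Theorems 4.9 and 2.4]{K} they are connected by flops, which preserve smoothness and the Euler characteristic. Flops also preserve the components of the fibres and the divisor of $\Omega$. Hence $Y_k$ is smooth and $\Omega$ trivializes its canonical bundle.

The general fibre is simply connected and every fibre has a reduced component, so $Y_k$ is simply connected. Thus $h^{1,0}=0$, and $h^{2,0}=0$ by Serre duality. The Picard group is generated over $\Q$ by $I$, by a fibre, and by the components of the reducible fibres. Therefore
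\[ h^{1,1}=7+1+(3\cdot1+2)=13,\qquad \chi(Y_k)=2\cdot24+4(18-24)=24 . \]
Since $\chi=2(h^{1,1}-h^{2,1})$, we get $h^{2,1}=1$.
\end{proof}

\section{The variation of the Hodge structures and the Picard--Fuchs equation}\label{sec:VHS}

\subsection{The Hermitian form}
Let $\iota:B\to\PP^1$ be the inclusion. By \cite{Z}, the space $H^1(\PP^1,\iota_*\Lambda_\Q)$ is a graded piece of the Leray filtration of $H^3(Y_k,\Q)$, compatibly with the Hodge structures and the cup products. It has $H^1(\PP^1,\iota_*T_\Q)$ as a direct summand. By Proposition \ref{prop:T} this summand has dimension $6\cdot2+4-2\cdot6=4$. Since $b_3(Y_k)=4$, we obtain
\[ H^3(Y_k,\Q)=H^1(\PP^1,\iota_*T_\Q). \]
So $K$ acts on $H^3(Y_k,\Q)$ by Hodge endomorphisms, and $\omega$ is an isometry. The intersection form is therefore $\mathrm{Tr}_{K/\Q}(h/\sqrt{-3})$ for a Hermitian form $h$ of rank 2.

\begin{prop}\label{prop:aniso}
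The form $h$ does not represent zero over $\Q_2$. It represents zero over $\Q_p$ for every prime $p>3$.
\end{prop}

\begin{proof}
The prime 2 is inert in $K$, so norms from $K\otimes\Q_2$ have even valuation. It suffices to show that $\det h$ has odd valuation. Since the rank is 2, this condition does not change if $h$ is multiplied by a rational number.

We use the self-dual local system $T_2=T\otimes\Z_2$, and write $\ell$ for the length over $\Z_2[\omega]$. There is an exact sequence
\[ H^1_c(B,T_2)\to H^1(B,T_2)\to\bigoplus_c T_2/(\gamma_c-1)T_2\to H^2_c(B,T_2), \]
where $\gamma_c$ runs over the seven local monodromies. Let $A$ be the torsion submodule of the third term. A transvection of index $n$ contributes $(J/nJ)\otimes\Z_2$ to $A$, and the point $\infty$ contributes $P/2P$. By Proposition \ref{prop:T},
\[ \ell(A)=(0+0+2)+(1+1+1)+2=7 . \]

Let $H$ be the image of $H^1_c$ in $H^1/\text{torsion}$. By Poincar\'e duality, its dual lattice $H^*$ is the preimage of $A$ in $H^1$, taken modulo torsion. So $H^*/H\simeq A_1/A_2$, where $A_1$ is the kernel of $A\to H^2_c$ and $A_2$ is the image of the torsion of $H^1$.

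The torsion submodules of $H^1$ and $H^2_c$ are dual to each other. Under this duality, the map from the first to $A$ is adjoint to the map from $A$ to the second, for the linking form of $A$. Hence $A_1$ is the annihilator of $A_2$, and
\[ \ell(H^*/H)=\ell(A)-2\ell(A_2) \]
is odd. This proves the first claim.

For $p>3$ the same argument applies with $A=0$. So $h$ admits a unimodular lattice at $p$, and it represents zero.
\end{proof}

\subsection{The deformations of $Y_k$}

\begin{prop}\label{prop:def}
For all but countably many $k$, the field $K$ acts by Hodge endomorphisms on the whole Kuranishi family of $Y_k$. On this family $F^2=H^{3,0}\oplus H^{2,1}$ is an eigenspace of $K$.
\end{prop}

\begin{proof}
A Calabi--Yau 3-fold has only countably many fibrations over $\PP^1$. The cross ratio of $\infty,p_1,p_3,q_0$ is a non constant function of $k$. So each isomorphism class contains $Y_k$ for only countably many $k$.

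Suppose that the first statement fails for uncountably many $k$. There are countably many Hilbert schemes, and the Kuranishi space of each $Y_k$ is a smooth curve by the theorem of Bogomolov, Tian and Todorov. So a single Kuranishi disc contains uncountably many of these 3-folds. On this disc $H^3(\ \cdot\ ,\Q)$ is constant and has countably many endomorphisms. Hence uncountably many of these 3-folds give the same action of $K$. The locus where this action is by Hodge endomorphisms is analytic and uncountable, so it is the whole disc. This is a contradiction.

The eigenspace of $K$ which contains $H^{3,0}$ is flat and has dimension 2. By the local Torelli theorem, a generator of $H^{3,0}$ and its derivative span $F^2$. So this eigenspace is $F^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y=Y_k$, with $k$ as in Proposition \ref{prop:def}. It is a Calabi--Yau 3-fold with the stated invariants by Proposition \ref{prop:CY}. The form $h$ has signature $(1,1)$ by the Hodge--Riemann relations on $H^{3,0}\oplus H^{2,1}$. So (1) follows from Proposition \ref{prop:aniso}.

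Transport the action of $K$ along a path in a family of Calabi--Yau 3-folds. The conclusion of Proposition \ref{prop:def} is an open condition on the path. It is also closed, because a Kuranishi disc is universal at each of its points and the Hodge condition is analytic. So the conclusion holds for every 3-fold deformation equivalent to $Y$.

Thus $F^2$ is flat in every family of such 3-folds. The monodromy preserves $F^2$ and its conjugate, so it commutes with $K$ and lies in $U(h)$. If $\gamma\in U(h)$ is unipotent and $\gamma\neq1$, then the image of $\gamma-1$ is an isotropic line, which is impossible. Over a punctured disc the monodromy is quasi-unipotent \cite{S}, so it has finite order. This proves (2).

The Hodge structure is determined by the line $H^{3,0}\subset F^2$, which is a point of the ball $\mathbb B^1$ of $h$. So the period map takes values in $\Gamma\backslash\mathbb B^1$, where $\Gamma$ is the stabilizer of the integral cohomology in $U(h)$. The group $SU(h)$ is the group of elements of norm 1 in a quaternion algebra over $\Q$, which is ramified exactly at the places where $h$ does not represent zero. It is ramified at 2, and split at $\infty$ and at all $p>3$. Hence it is ramified at 3 as well. It is the division algebra of discriminant 6, so $\Gamma\backslash\mathbb B^1$ is compact. This proves (3).
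\end{proof}

\begin{cor}
The Picard--Fuchs equation of any non isotrivial algebraic 1-parameter family of deformations of $Y$ has order 2. None of its local solutions contains a logarithm, at any singular point.
\end{cor}

\begin{proof}
The derivatives of the holomorphic 3-form span the flat bundle $F^2$, which has rank 2. All the local monodromies have finite order.
\end{proof}

\begin{rem}
The 3-fold $Y$ does degenerate, although its Hodge structure does not. Indeed, by \cite{FL} the moduli space of polarized Calabi--Yau 3-folds with $\chi>-24$ contains no complete curve. So the moduli curve of $Y$ has boundary points, and by Theorem \ref{main} the limit Hodge structure at each of them is pure.
\end{rem}

\end{document}
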